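\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\FS}{\mathrm{FS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\textup{(\roman*)},itemsep=3pt}

\title{K\"ahler-Ricci shrinkers with unbounded curvature}
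\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that a complete shrinking gradient Ricci soliton
need not have bounded curvature. In every complex dimension $n\ge7$, we
construct smooth complete K\"ahler-Ricci shrinkers whose curvature
tensor is unbounded. They live on line bundles over Fano manifolds, and
they arise as limits of compact solitons whose dimensions tend to
infinity. Their curvature is forced to be unbounded by an algebraic
obstruction to the Type I bound for collapsing K\"ahler-Ricci flows.
The same obstruction shows that Type II singularities occur on compact
del Pezzo fibrations all of whose smooth fibres are K\"ahler-Einstein.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

This paper concerns the geometry at infinity of the solitons which
model finite-time singularities of the Ricci flow. Our starting point
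is the work of Jian and Song \cite{JS1,JS2} on the analytic minimal
model program of Song and Tian \cite{ST}. They prove that the scalar
curvature of a compact K\"ahler-Ricci flow blows up at most at the
Type I rate. They deduce that the Type I rescalings at any fixed point
subconverge to a shrinking soliton on a normal variety. This soliton
can be singular, and then the flow has no Type I bound for its full
curvature tensor. One might hope that a \emph{smooth} shrinker, at
least, always has bounded geometry. We shall see that this is false.

\medskip
We first fix the setting. A \emph{Ricci shrinker} is a complete
Riemannian manifold $(X,g)$ with a function $f$ such that
$\Ric_g+\nabla^2f=\frac12g$. A \emph{K\"ahler-Ricci shrinker} is a
complete K\"ahler manifold $(X,\omega)$ with a function $f$ such that
$\nabla^{1,0}f$ is holomorphic and
\begin{equation}\label{eq:shrinker}
 \Ric(\omega)+\ddbar f=\omega .
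\end{equation}
In this case $g=2\omega(\,\cdot\,,J\,\cdot\,)$ is a Ricci shrinker.
A shrinker generates a self-similar Ricci flow, and this flow satisfies
the Type I bound
\begin{equation}\label{eq:typeI}
 |\Rm|\le\frac{C}{T-t}
\end{equation}
exactly when the shrinker has bounded curvature. The following is a
long-standing problem in the subject.

\begin{question}\label{q:bounded}
Does every complete Ricci shrinker have bounded curvature? Is this true
at least for K\"ahler-Ricci shrinkers?
\end{question}

The answer is positive in low dimensions. In real dimension at most
three, it follows from the classification of shrinkers; see
\cite{CCZ}. In real dimension four, Munteanu and J.~Wang \cite{MW}
proved that a bound for the scalar curvature implies a bound for the
full curvature. Li and B.~Wang \cite{LWsurfaces} proved that every
K\"ahler-Ricci shrinker of complex dimension two has bounded curvature,
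which completed the classification in that dimension. In general
dimension, Munteanu and M.-T.~Wang \cite{MMW} showed that the curvature
grows at most polynomially when the Ricci curvature is bounded. Bounded
curvature is a hypothesis in much of the structure theory at infinity,
beginning with the splitting theorem of Naber \cite{Naber}. To our
knowledge, it holds for all previously constructed examples, such as
those of \cite{FIK,DW,FW,BCCD}.

In the K\"ahler case, much is now known without curvature assumptions.
Sun and Zhang \cite{SZ} proved that a K\"ahler-Ricci shrinker is a Fano
fibration over an affine variety, and Hallgren and Zhang \cite{HZ}
extended this to singular tangent flows. Esparza and Zhang \cite{EZ}
proved uniqueness and K-polystability. Li and Zhang \cite{LZ1,LZ2}
studied the scalar curvature and the asymptotic geometry.

\subsection{Unbounded curvature}

Our main result answers both parts of Question~\ref{q:bounded}.

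\begin{theorem}\label{thm:main}
For every $n\ge7$, there is a smooth complete K\"ahler-Ricci shrinker
$X$ of complex dimension $n$ with
\[
 \sup_X|\Rm|=\infty .
\]
Consequently, there are complete Ricci shrinkers with unbounded
curvature in every real dimension at least $14$.
\end{theorem}

The underlying manifolds are easy to describe. Let $k\ge4$, and let
$q(v,z)$ be a form of bidegree $(2k-2,4)$ whose zero divisor
$B\subset\PP^k\times\PP^2$ is smooth. Let
\begin{equation}\label{eq:example}
 \sigma:M\longrightarrow\PP^k\times\PP^2,\qquad
 L=\sigma^*\cO(1,0),\qquad X=\operatorname{Tot}(L^{-1}),
\end{equation}
where $\sigma$ is the double cover branched along $B$. Then $X$ has
dimension $n=k+3$. The sections of $\cO(1)$ on $\PP^k$ define a proper
map $\Phi:X\to\CC^{k+1}$. Its fibre over $v\ne0$ is the double plane
branched along the quartic $q(v,\cdot)=0$. This is a del Pezzo surface
of degree two whenever the quartic is smooth.

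\begin{theorem}\label{thm:examples}
Let $X$ be as in \eqref{eq:example}.
\begin{enumerate}
\item There is a complete K\"ahler-Ricci shrinker on $X$ for which
$\nabla^{1,0}f$ is a positive multiple of the Euler vector field of
$L^{-1}$.
\item Suppose that one of the quartics $q(v,\cdot)=0$ has a node as its
only singularity, as is the case for general $q$. Then this shrinker
has unbounded curvature.
\end{enumerate}
\end{theorem}

The bundle $L$ is not ample, and we have no asymptotic model for the
metric. We obtain it instead from compact solitons on the Fano
manifolds $\PP(L^{-1}\oplus\CC^N)$ by letting $N\to\infty$. The extra
dimensions contribute a weight $(1-\mu/N)^{N-1}$, where $\mu$ is the
moment map, and this weight tends to $e^{-\mu}$. The work lies in
estimates which do not depend on $N$.

Several ideas in this construction have appeared elsewhere. The
approximation is an analogue of the classical derivation of the
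Gaussian measure from spheres of large dimension. Partial Legendre
transforms of invariant potentials are used in \cite{LT,RWN}. Our
estimate in the radial variable is modeled on the theory of moment
measures \cite{CEK}. The transfer of a Moser-Trudinger inequality to a
branched cover follows Arezzo, Ghigi and Pirola \cite{AGP}.

\subsection{Fibres of Type I flows}

The second part of Theorem~\ref{thm:examples} comes from a restriction
on the fibres of any collapsing Type I flow. Let $X$ be a connected
complex manifold, and let $\Phi:X\to Y$ be a proper surjective
holomorphic map with connected fibres onto a normal complex space.
Assume that $\ell=\dim X-\dim Y\ge1$. Let $Y^\circ$ be the set of
smooth points of $Y$ over which $\Phi$ is a submersion, and write
$X_y=\Phi^{-1}(y)$. We consider complete solutions of
\begin{equation}\label{eq:flow}
 \partial_t\omega=-\Ric(\omega),\qquad
 [\omega(t)|_{X_y}]=2\pi(T-t)\,c_1(X_y)
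 \qquad(0\le t<T,\ y\in Y^\circ).
\end{equation}

\begin{theorem}\label{thm:fibres}
Assume either that $Y$ is affine, or that $X$ is compact and the
limiting class of the flow is the pullback of a K\"ahler class on $Y$.
Suppose that \eqref{eq:flow} satisfies the Type I bound
\eqref{eq:typeI}. Then for every $y\in Y$ with $\dim X_y=\ell$, there
are points $y_j\in Y^\circ$ tending to $y$ such that the complex
manifolds $X_{y_j}$ converge smoothly, up to diffeomorphism, to a Fano
manifold.
\end{theorem}

Thus a Type I flow cannot have a singular fibre which is separated in
moduli from all smooth ones. This also has a consequence for compact
flows.

\begin{corollary}\label{cor:threefold}
Let $X$ be the double cover of $\PP^1\times\PP^2$ branched along a
general divisor of bidegree $(2,4)$, and let $\Phi:X\to\PP^1$ be the
projection. Let $T>0$ and let $\theta_Y$ be a K\"ahler form on $\PP^1$.
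For every initial K\"ahler metric in $2\pi Tc_1(X)+\Phi^*[\theta_Y]$,
the K\"ahler-Ricci flow develops a Type II singularity at time $T$.
\end{corollary}

Finite-time singularities on compact K\"ahler surfaces are of Type I
\cite{CHM,CCHZ,XZ}. Type II examples were found on Fano manifolds
without solitons by Li, Tian and Zhu \cite{LTZ} and by Miao and Tian
\cite{MT}. In Corollary~\ref{cor:threefold}, every smooth fibre is
K\"ahler-Einstein \cite{Tian90}. For \emph{bundles} with such fibres,
Jian and Song \cite{JSbundles} proved the Type I bound.

The following picture motivated the construction, although it plays no
role in the proofs. Far out in the shrinker, the fibres of $\Phi$
should be almost K\"ahler-Einstein. Near a nodal fibre these metrics
develop an orbifold point \cite{OSS}, while the total space stays
smooth. Curvature must then concentrate, as it does in the collapsing
Calabi-Yau threefolds of Y.~Li \cite{YLi}. We do not determine the rate
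of growth of the curvature or the least dimension in which it can be
unbounded. We neither use nor prove the uniqueness conjecture for
tangent flows \cite[Conjecture~1.3]{JS2}.

\medskip
Section~\ref{sec:background} sets up notation and states the results
that we quote. In Section~\ref{sec:compact}, we construct the compact
solitons. Section~\ref{sec:estimates} contains the estimates
independent of $N$ and the proof of Theorem~\ref{thm:examples}(i).
Theorem~\ref{thm:fibres} is proved in Section~\ref{sec:fibres}, and the
remaining statements in Section~\ref{sec:unbounded}.

\section{Background}\label{sec:background}

\subsection{}
Until the end of Section~\ref{sec:estimates}, $M$, $L$ and $X$ are as
in \eqref{eq:example}, and $m=\dim M=n-1$. Let $\Gamma$ be the group of
order two generated by the covering involution. It acts on $L$, because
$L$ is a pullback. By adjunction,
\[
 -K_M=\sigma^*\cO(2,1),\qquad -K_M-L=\sigma^*\cO(1,1),
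\]
and both bundles are ample. Let $\omega_1,\omega_2\in2\pi c_1(\cO(1))$
be the Fubini-Study forms of $\PP^k$ and $\PP^2$. Choose a smooth
$\Gamma$-invariant function $u_0$ on $M$ such that
\begin{equation}\label{eq:forms}
 \theta=\sigma^*\omega_1\ge0,\qquad
 \rho=\sigma^*(2\omega_1+\omega_2)+\ddbar u_0
 \qquad\text{satisfy}\qquad \rho-\theta>0 .
\end{equation}
Let $dV$ be the smooth probability volume form on $M$ with Ricci form
$\rho$.

For $w\in L^{-1}$, put $s=\log|w|^2$, and let $\vartheta$ be the
angular variable on the fibres. Set
\[
 \xi=w\,\partial_w,\qquad
 \Omega=\frac1{2\pi}\,dV\wedge ds\wedge d\vartheta .
\]
Away from the zero section, $\ddbar s=\theta$ and $\Ric(\Omega)=\rho$.
The form $e^s\Omega$ extends to a smooth positive volume form on $X$.
A function invariant under rotation of the fibres is a function of
$(x,s)\in M\times\RR$, and $\xi$ acts on it as $\partial_s$.

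For such a function $\psi$, write
\[
 \omega_\psi=\rho+\ddbar\psi,\qquad \mu=\psi_s .
\]
If $\omega_\psi>0$, then $\nabla^{1,0}\mu=\xi$ and
$|\partial\mu|^2=|\xi|^2=\psi_{ss}$. Suppose that $\psi_s(x,\cdot)$
maps $\RR$ onto $(-1,N)$ for every $x$. The partial Legendre transform
\begin{equation}\label{eq:legendre}
 \varphi_\lambda(x)=\min_{s\in\RR}\bigl(\psi(x,s)-\lambda s\bigr),
 \qquad -1<\lambda<N,
\end{equation}
is smooth in $(x,\lambda)$ and concave in $\lambda$. Put
$\eta_\lambda=\rho+\lambda\theta+\ddbar\varphi_\lambda$.
Differentiating $\psi=\varphi_\mu+\mu s$, and using
$\partial_\lambda\varphi_\lambda=-s$ at $\lambda=\mu$, we find
\begin{equation}\label{eq:splitting}
 \omega_\psi=\eta_\mu+\frac{\sqrt{-1}\,\partial\mu\wedge\dbar\mu}{\psi_{ss}},
 \qquad
 \omega_\psi^n=n\,\eta_\mu^m\wedge d\mu\wedge d\vartheta .
\end{equation}
In particular, each $\eta_\lambda$ is a K\"ahler form on $M$. Its
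volume is
\[
 V(\lambda)=\int_M(\rho+\lambda\theta)^m=\mathrm{const}\cdot(2+\lambda)^k .
\]

Let $E_\lambda$ be the normalized Monge-Amp\`ere energy of the form
$\rho+\lambda\theta$. It is determined by $E_\lambda(0)=0$ and
\[
 \delta E_\lambda(\varphi)=\frac1{V(\lambda)}\int_M\delta\varphi\,
      (\rho+\lambda\theta+\ddbar\varphi)^m .
\]
For $\lambda\ge-1$ we have $\rho+\lambda\theta\le(2+\lambda)\rho$.
Hence every bounded $(\rho+\lambda\theta)$-plurisubharmonic function
satisfies
\begin{equation}\label{eq:supmean}
 E_\lambda(\varphi)\le\sup_M\varphi\le\int_M\varphi\,dV+C(2+\lambda).
\end{equation}
By Tian's estimate \cite{Tian87}, there is also $\alpha\in(0,1)$ such
that
\begin{equation}\label{eq:alpha}
 \int_M\exp\Bigl(-\alpha\Bigl(\varphi-\int_M\varphi\,dV\Bigr)\Bigr)dV\le C
 \qquad\text{when }|\lambda|\le1 .
\end{equation}

\subsection{}
We shall use the variational construction of compact solitons due to
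Berman and Witt Nystr\"om \cite{BWN}; see also \cite{HL}. Let $W$ be a
Fano manifold of dimension $d$, let $K$ be a compact group of
automorphisms with a distinguished central circle, and let $b\in\RR$.
Fix a $K$-invariant volume form $\Omega_W$ with Ricci form
$\omega_W>0$. For a smooth $K$-invariant K\"ahler potential $u$, let
$\mu_u$ be the canonically normalized moment map of the circle for
$\omega_W+\ddbar u$. Let $\cE$ be a functional whose differential at
$u$ is the probability measure proportional to
$e^{-b\mu_u}(\omega_W+\ddbar u)^d$. The modified Ding functional is
\[
 \cD(u)=-\log\int_We^{-u}\,\Omega_W-\cE(u).
\]

\begin{theorem}[\cite{BWN,HL}]\label{thm:variational}
Suppose that $\cD$ has a minimizing sequence of smooth $K$-invariant
potentials along which $\sup u$ is bounded above and $\cE(u)$ is
bounded below. Then the infimum of $\cD$ over these potentials is
attained by a smooth $K$-invariant solution of
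\[
 e^{-b\mu_u}(\omega_W+\ddbar u)^d=\mathrm{const}\cdot e^{-u}\,\Omega_W .
\]
\end{theorem}

The group $K$ causes no change in the usual argument. The sequence
subconverges to a $K$-invariant potential of finite energy. By lower
semicontinuity, monotone regularization and averaging, the limit
minimizes $\cD$ among all such potentials. The Euler-Lagrange equation
then holds against $K$-invariant test functions, which suffices because
both of its sides are $K$-invariant. Finally, finite-energy solutions
on a Fano manifold are smooth.

\subsection{}
In Section~\ref{sec:fibres}, we need two results on blow-up limits. A
point is called \emph{singular} if the curvature of the flow is
unbounded on every neighborhood of it as $t\to T$.

\begin{theorem}[Naber \cite{Naber}; Enders-M\"uller-Topping
\cite{EMT}]\label{thm:EMT}
Let $(X,g(t))$, $0\le t<T$, be a complete Ricci flow satisfying
\eqref{eq:typeI}, and let $p$ be a singular point. For any $t_j\to T$,
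a subsequence of $(X,(T-t_j)^{-1}g(t_j),p)$ converges smoothly, in the
pointed Cheeger-Gromov sense, to a complete Ricci shrinker.
\end{theorem}

\begin{theorem}[Sun-Zhang {\cite[Theorem~3.1]{SZ}}]\label{thm:SZ}
A K\"ahler-Ricci shrinker $Z$ is quasi-projective. It admits a
projective surjective morphism $\pi:Z\to Y_Z$ with connected fibres
onto a normal affine variety, such that $-K_Z$ is $\pi$-ample.
\end{theorem}

In particular, every bounded holomorphic function on $Z$ descends to
$Y_Z$ and is therefore constant.

\section{Compact solitons of large dimension}\label{sec:compact}

In this section, we construct a soliton on each of the manifolds
\[
 X_N=\PP(L^{-1}\oplus\CC^N),\qquad N\ge4,
\]
where $\PP$ denotes the bundle of lines. The strategy is to bound the
Ding functional from below by applying a Moser-Trudinger inequality to
each of the functions $\varphi_\lambda$. Here and in
Section~\ref{sec:estimates}, constants are independent of $N$ unless we
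say otherwise.

\subsection{}
Write the points of $X_N$ as $[w:\zeta]$, and extend $s$ by
$s=\log(|w|^2/|\zeta|^2)$. We regard $X$ as the locus
$\zeta=(1,0,\dots,0)$, so that its closure is $X_1$. Where $w$ and
$\zeta$ are nonzero, $\ddbar s=\theta-\omega_\FS$, with
$\omega_\FS=\ddbar\log|\zeta|^2$ pulled back from $\PP^{N-1}$. For a
function $\psi(x,s)$, set
\[
 \hat\omega_\psi=\rho+N\omega_\FS+\ddbar\psi .
\]
Its restriction to $X$ is $\omega_\psi$. For $N\ge1$, define the
reference potential
\[
 \psi^0_N=-s+(N+1)\log\bigl(1+e^s/N\bigr).
\]
The corresponding form is
\[
 \rho-\theta+(N+1)\ddbar\log\bigl(N|\zeta|^2+|w|^2\bigr),
\]
which is K\"ahler on $X_N$ by \eqref{eq:forms}. It is the Ricci form of
the smooth positive volume form
$e^{-\psi^0_N}\Omega\wedge\omega_\FS^{N-1}$. Thus $X_N$ is Fano.

Let $K=\Gamma\times U(1)\times U(N)$. Let $\cH_N$ be the set of
$\psi(x,s)$ such that $\psi-\psi^0_N$ extends to a smooth $K$-invariant
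function on $X_N$ and $\hat\omega_\psi$ is K\"ahler. Every
$K$-invariant K\"ahler potential on $X_N$ arises in this way. For
$\psi\in\cH_N$, the function $\mu=\psi_s$ extends to the moment map of
$U(1)$, with image $[-1,N]$. As in \eqref{eq:splitting},
\begin{equation}\label{eq:bigvolume}
 \hat\omega_\psi^{\,m+N}=\mathrm{const}\cdot(N-\mu)^{N-1}\,
  \eta_\mu^m\wedge d\mu\wedge d\vartheta\wedge\omega_\FS^{N-1}.
\end{equation}

For a real number $b_N$, define a weight and a probability measure on
$(-1,N)$ by
\[
 g_N(\lambda)=\Bigl(1-\frac\lambda N\Bigr)^{N-1}e^{-b_N\lambda},\qquad
 d\nu_N=Z_N^{-1}g_N(\lambda)V(\lambda)\,d\lambda .
\]
The mean of $\nu_N$ decreases strictly from $N$ to $-1$ as $b_N$ runs
through $\RR$. We fix $b_N$ by the condition
\begin{equation}\label{eq:meanzero}
 \int\lambda\,d\nu_N=0 .
\end{equation}

\begin{lemma}\label{lem:weight}
We have $0\le b_N\le C$ and $C^{-1}\le Z_N\le C$. The density of
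$\nu_N$ is at most $Ce^{-\lambda/4}$ everywhere, and at least $C^{-1}$
on $(-1,1]$. Moreover, $\nu_N\{\lambda<0\}\le2/3$.
\end{lemma}

\begin{proof}
The function $\lambda(N-\lambda)^{N-1}$ has the primitive
$-(1+\lambda)(N-\lambda)^N/(N+1)$, so its integral over $(-1,N)$
vanishes. Since $V$ is increasing, the mean would be nonnegative for
$b_N=0$. Hence $b_N\ge0$.

The factor $(1-\lambda/N)^{N-1}$ is bounded between positive constants
on $[-1,1]$, and it is at most $e^{-\lambda/2}$ for $\lambda\ge0$. If
$b_N$ exceeded a large fixed constant, the negative part of
\eqref{eq:meanzero} would therefore outweigh the positive part. This
bounds $b_N$, and the bounds for $Z_N$ and the density follow.

Finally, the density is log-concave and has mean zero. Gr\"unbaum's
inequality (see \cite[Lemma~5.4]{LV}) gives
$\nu_N\{\lambda<0\}\le1-1/e<2/3$.
\end{proof}

For $\psi\in\cH_N$, put
\[
 \overline\varphi=\int\varphi_\lambda\,d\nu_N,\qquad
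 \cE_N(\psi)=\int E_\lambda(\varphi_\lambda)\,d\nu_N,
\]
\[
 \cD_N(\psi)=-\log\int_Xe^{-\psi}\,\Omega-\cE_N(\psi).
\]
By \eqref{eq:legendre}, the variation of $\varphi_\lambda(x)$ is the
value of $\delta\psi$ at the point over $x$ where $\mu=\lambda$.
Together with \eqref{eq:bigvolume}, this shows that the differential of
$\cE_N$ is the probability measure proportional to
$e^{-b_N\mu}\hat\omega_\psi^{\,m+N}$. Hence $\cD_N$ is, up to an
additive constant, the functional of Theorem~\ref{thm:variational} for
$W=X_N$ and $b=b_N$.

\subsection{}
The next proposition supplies the stability needed for existence. It is
the reason for the assumption $k\ge4$.

\begin{proposition}\label{prop:MT}
There exist $p>1$ and $C>0$ such that, for all $N\ge4$ and all
$\psi\in\cH_N$,
\begin{equation}\label{eq:MT}
 \int_Me^{-p(\overline\varphi-\cE_N(\psi))}\,dV\le C .
\end{equation}
\end{proposition}

\begin{proof}
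Write $P=\PP^k\times\PP^2$, and let $dV_P$ be its homogeneous
probability measure. Put
\[
 \beta_\lambda=(2+\lambda)\omega_1+\omega_2,\qquad
 \delta(\lambda)=\min\Bigl\{\frac5{2+\lambda},\,3\Bigr\}.
\]
The normalized volume form of $\beta_\lambda$ is $dV_P$, and
\[
 \Ric(\beta_\lambda)=(k+1)\omega_1+3\omega_2\ge\delta(\lambda)\beta_\lambda .
\]
Let $E$ be the normalized energy of $\beta_\lambda$. We first recall
why every bounded $\beta_\lambda$-plurisubharmonic function $\phi$
satisfies
\begin{equation}\label{eq:sharpMT}
 \int_Pe^{-\delta(\lambda)(\phi-E(\phi))}\,dV_P\le1 .
\end{equation}
Write $\delta=\delta(\lambda)$, and let $\phi_t$ be the weak geodesic
from $0$ to $\phi$. The metrics $e^{-\delta\phi_t}dV_P$ on $-K_P$ have
nonnegative curvature in space and time jointly, and $E(\phi_t)$ is
affine. By Berndtsson's theorem \cite{Ber}, the function
\[
 F(t)=-\frac1\delta\log\int_Pe^{-\delta\phi_t}dV_P-E(\phi_t)
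\]
is convex. Since $|\phi_t|=O(t)$ and $E(\phi_t)\le\int\phi_t\,dV_P$, we
have $F(0)=0$ and $F(t)\ge-O(t^2)$. Hence $F(1)\ge0$, which is
\eqref{eq:sharpMT}.

The function $\varphi_\lambda+u_0$ is $\Gamma$-invariant, so it
descends to a continuous $\beta_\lambda$-plurisubharmonic function
$\phi^\lambda$ on $P$. The cocycle property of the energy gives
$|E(\phi^\lambda)-E_\lambda(\varphi_\lambda)|\le\|u_0\|_\infty$. Thus
\[
 \Psi=\int\bigl(\phi^\lambda-E(\phi^\lambda)\bigr)\,d\nu_N
 \qquad\text{satisfies}\qquad
 \bigl|\sigma^*\Psi-(\overline\varphi-\cE_N(\psi))\bigr|\le2\|u_0\|_\infty .
\]
Define $\delta_N$ by $\delta_N^{-1}=\int\delta(\lambda)^{-1}d\nu_N$.
We apply Jensen's inequality for the probability measure
$\delta_N\,\delta(\lambda)^{-1}d\nu_N$ at each point of $P$, and then
use \eqref{eq:sharpMT}. This gives
\[
 \int_Pe^{-\delta_N\Psi}\,dV_P\le1 .
\]
For $\lambda\ge-1$ we have
$\delta(\lambda)^{-1}\le\frac{2+\lambda}5+\frac2{15}\mathbf 1_{\{\lambda<0\}}$.
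By \eqref{eq:meanzero} and Lemma~\ref{lem:weight},
\[
 \frac1{\delta_N}\le\frac25+\frac2{15}\cdot\frac23=\frac{22}{45}<\frac12 .
\]
Consequently $\int_Pe^{-\delta_0\Psi}dV_P\le1$ for $\delta_0=45/22>2$.

Locally the cover is given by $y^2=q$, so
$\sigma_*dV\le C|q|^{-1}dV_P$, where $|q|$ is the Fubini-Study norm of
the defining section of $B$. As $B$ is smooth, $|q|^{-1}\in L^r(P)$ for
all $r<2$. Fix $p$ with $1<p<\delta_0/2$. The exponent conjugate to
$\delta_0/p$ is less than $2$, and H\"older's inequality yields
\eqref{eq:MT}.
\end{proof}

Replacing $\psi(x,s)$ by $\psi(x,s+s_0)+c_0$ preserves $\cH_N$ and
adds $\lambda s_0+c_0$ to $\varphi_\lambda$. By \eqref{eq:meanzero}, it
does not change $\cD_N$. The function
\[
 I(\lambda)=\int_M\varphi_\lambda\,dV
\]
is concave, so we can arrange that
\begin{equation}\label{eq:normalization}
 I(0)=\max_\lambda I(\lambda)=0 .
\end{equation}
We call such a potential \emph{normalized}.

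\begin{proposition}\label{prop:compact}
For every $N\ge4$, there is a normalized $\psi\in\cH_N$ solving
\begin{equation}\label{eq:MAN}
 g_N(\mu)\,\omega_\psi^n=A_N\,e^{-\psi}\,\Omega,\qquad C^{-1}\le A_N\le C .
\end{equation}
Moreover, there are $\varepsilon\in(0,1)$ and $p_1>1$, independent of
$N$, and a function $G_N$ on $M$ such that
\begin{equation}\label{eq:Lp}
 e^{-\psi(x,s)}\le G_N(x)\,e^{-\varepsilon|s|/2},\qquad
 \|G_N\|_{L^{p_1}(dV)}\le C .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ so small that
$1/p_1:=(1-\varepsilon)/p+\varepsilon/\alpha<1$. Let $\psi\in\cH_N$ be
normalized. By \eqref{eq:MT}, \eqref{eq:alpha} and H\"older's
inequality,
\begin{equation}\label{eq:holder}
 \bigl\|e^{-(1-\varepsilon)\overline\varphi-\varepsilon\varphi_\lambda}\bigr\|_{L^{p_1}}
 \le Ce^{-(1-\varepsilon)\cE_N(\psi)-\varepsilon I(\lambda)},
 \qquad|\lambda|<1 .
\end{equation}

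We next integrate in the variable $s$. Put
$\tau(\lambda)=\mathbf 1_{\{\lambda>0\}}-\nu_N\{\lambda>0\}$. Then
$(1\pm\tau)\nu_N$ are probability measures, and
\[
 \kappa:=\int\lambda\,\tau\,d\nu_N=\int_{\lambda>0}\lambda\,d\nu_N\ge C^{-1}.
\]
Integrating the inequality $\psi\ge\varphi_\lambda+\lambda s$ against
these two measures gives
\begin{equation}\label{eq:tent}
 \psi(x,s)\ge\overline\varphi(x)
   +\Bigl|\kappa s+\int\varphi_\lambda(x)\,\tau\,d\nu_N\Bigr| .
\end{equation}
We also have $\psi\ge\varphi_0$. Taking a convex combination of the two
lower bounds, we obtain
\[
 \int_\RR e^{-\psi(x,s)}ds\le\frac2{(1-\varepsilon)\kappa}\,
 e^{-(1-\varepsilon)\overline\varphi(x)-\varepsilon\varphi_0(x)} .
\]
By \eqref{eq:holder} with $\lambda=0$, and by \eqref{eq:supmean},
\begin{equation}\label{eq:coercive}
 \cD_N(\psi)\ge-\varepsilon\,\cE_N(\psi)-C,\qquad
 \cE_N(\psi)\le\int I\,d\nu_N+C\le C .
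\end{equation}

Thus $\inf\cD_N\ge-C$. For an upper bound, we test with $\psi_N^0$. We
have $\psi^0_N\le-s+2e^s$, so $\int e^{-\psi^0_N}\Omega\ge1/2$. The
Legendre transform of $\psi_N^0$ is independent of $x$ and equals
\[
 \varphi^0_\lambda=-(1+\lambda)\log(1+\lambda)
  +(1+\lambda)\log\frac{N+1}N+(N-\lambda)\log\frac{N+1}{N-\lambda}.
\]
The last two terms are nonnegative, so $\cE_N(\psi^0_N)\ge-C$ by
Lemma~\ref{lem:weight}. Hence $\inf\cD_N\le C$.

Along a normalized minimizing sequence, $\cE_N$ is bounded by
\eqref{eq:coercive}. By \eqref{eq:supmean},
\[
 \sup(\psi-\psi^0_N)\le\sup_{x,\lambda}(\varphi_\lambda-\varphi^0_\lambda)
\]
is bounded above by a constant depending on $N$.
Theorem~\ref{thm:variational} therefore provides a smooth minimizer
$\psi$, which we normalize. By \eqref{eq:splitting} and
\eqref{eq:bigvolume}, its equation is \eqref{eq:MAN}, with
\[
 A_N=2\pi n\,Z_N\Bigl(\int_Xe^{-\psi}\Omega\Bigr)^{-1}
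    =2\pi n\,Z_N\,e^{\cD_N(\psi)+\cE_N(\psi)} .
\]
Both functionals are uniformly bounded at $\psi$, which gives the
bounds for $A_N$.

Finally, \eqref{eq:coercive} shows that $\int I\,d\nu_N\ge-C$. The
function $I$ is nonpositive and monotone on each side of $0$, and
$\nu_N$ gives definite mass to $(-1,-\frac12]$ and to $[\frac12,1]$.
Hence $I(\pm\frac12)\ge-C$. By \eqref{eq:tent} and \eqref{eq:legendre},
\[
 \psi\ge(1-\varepsilon)\overline\varphi
        +\varepsilon\bigl(\varphi_{\pm1/2}\pm\tfrac s2\bigr).
\]
In view of \eqref{eq:holder}, estimate \eqref{eq:Lp} holds with
$G_N=\sum_\pm e^{-(1-\varepsilon)\overline\varphi-\varepsilon\varphi_{\pm1/2}}$.
\end{proof}

\section{Estimates independent of the dimension}\label{sec:estimates}

In this section, we prove Theorem~\ref{thm:examples}(i). Throughout,
$\psi$ denotes the solution in Proposition~\ref{prop:compact}, and
$\omega=\omega_\psi$. We begin with a gradient estimate for the moment
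map. It will control the growth of $\psi$, and it will also give the
completeness of the limit.

\begin{lemma}\label{lem:gradient}
The function $H=|\partial\mu|^2=\psi_{ss}$ satisfies
\begin{equation}\label{eq:gradient}
 H\le1+\mu,\qquad H\le N(N-\mu).
\end{equation}
\end{lemma}

\begin{proof}
We work on the compact manifold $(X_N,\hat\omega_\psi)$, where
\[
 e^{-b_N\mu}\,\hat\omega_\psi^{\,m+N}
 =\mathrm{const}\cdot e^{-\psi}\,\Omega\wedge\omega_\FS^{N-1}.
\]
Let $\mathcal L=\tr_{\hat\omega_\psi}\ddbar-b_N\xi$, acting on
invariant functions. The Lie derivative of $\hat\omega_\psi$ along
$\operatorname{Re}\xi=\partial_s$ is $\ddbar\mu$. Differentiating the
logarithm of the equation once and twice along this vector field gives
\[
 \mathcal L\mu=-\mu,\qquad \mathcal LH=|\ddbar\mu|^2-H .
\]
Let $e=\pm1$, and let $\beta$ be a constant with $\beta+e\mu>0$ on
$X_N$. Let $Q>0$ be the maximum of $H/(\beta+e\mu)$. At a point where
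it is attained, $\xi\ne0$ and $\dbar H=eQ\,\dbar\mu$. Since $H=\xi\mu$
and $\xi=\nabla^{1,0}\mu$ is holomorphic, this says that $\xi$ is an
eigenvector of $\ddbar\mu$ with eigenvalue $eQ$. At that point,
\[
 0\ge\mathcal L\bigl(H-Q(\beta+e\mu)\bigr)
  \ge Q^2-Q(\beta+e\mu)+eQ\mu=Q^2-\beta Q .
\]
Hence $H\le\beta(\beta+e\mu)$. Now let $\beta\downarrow1$ with $e=1$,
and $\beta\downarrow N$ with $e=-1$.
\end{proof}

For an integer $a\ge1$, let $\chi_a=\omega_{\psi^0_a}$. This is a fixed
K\"ahler form on the compactification $X_1$ of $X$, since it is the
restriction of a K\"ahler form on $X_a$. We obtain the $C^0$ estimate
by truncating the slope of $\psi$ at $a$, which places the problem in
the fixed class $[\chi_a]$.

\begin{lemma}\label{lem:C0}
For every integer $a\ge1$ there is $C_a>0$ such that, for all
$N\ge2a+2$,
\begin{equation}\label{eq:C0}
 \psi\ge\psi^0_a-C_a\ \text{ on }X,\qquad
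 \psi\le\psi^0_a+C_a\ \text{ on }\{\mu\le a\}.
\end{equation}
Moreover,
\begin{equation}\label{eq:mubounds}
 \{\mu\le a\}\subset\{s\le C_a\},\qquad 1+\mu\le C(1+e^s).
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
 \psi^a=\psi\ \text{ on }\{\mu\le a\},\qquad
 \psi^a=\varphi_a+as\ \text{ on }\{\mu\ge a\}.
\]
Then $\psi^a\le\psi$, and the two pieces agree to first order along the
smooth hypersurface $\{\mu=a\}$. The function $\psi^0_a-as$ is smooth
near the divisor $X_1\setminus X$, so $v=\psi^a-\psi^0_a$ extends to a
$C^{1,1}$ function on $X_1$. The form $\chi_a+\ddbar v$ equals $\omega$
on $\{\mu<a\}$. On $\{\mu>a\}$ it is the pullback of $\eta_a$, whose
$n$-th power vanishes. Thus $v$ is $\chi_a$-plurisubharmonic.

Since $g_N\ge C_a^{-1}$ on $[-1,a]$, \eqref{eq:MAN} gives
$(\chi_a+\ddbar v)^n\le C_ae^{-\psi}\Omega$. The volume form $\chi_a^n$
is comparable to $e^{-|s|}\Omega$. By \eqref{eq:Lp},
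\[
 F:=\frac{(\chi_a+\ddbar v)^n}{\chi_a^n}\le C_a\,G_N\,e^{(1-\varepsilon/2)|s|}.
\]
Choose $p_2\in(1,p_1]$ with $p_2(1-\varepsilon/2)<1$. Then
$\int F^{p_2}\chi_a^n\le C_a$, and Ko\l odziej's theorem \cite{Kol} on
$(X_1,\chi_a)$ bounds the oscillation of $v$ by $C_a$. The function
$\min_s\psi^a=\varphi_0$ has mean zero on $M$, while $\min_s\psi^0_a$
is a fixed constant. It follows that $|v|\le C_a$, which proves
\eqref{eq:C0}.

On $\{\mu\le a\}$, we compare the upper bound in \eqref{eq:C0} for $a$
with the lower bound for $a+1$; the argument above also applies to
$a+1$ when $N\ge2a+2$. Since $\psi^0_{a+1}-\psi^0_a\to\infty$ as
$s\to\infty$, we obtain the inclusion in \eqref{eq:mubounds}.

For the last inequality, take $a=1$, and note that
$\psi^0_1=|s|+O(1)$. Letting $s\to\infty$ in $|v|\le C$ gives
$|\varphi_1|\le C$. On $\{\mu=1\}$ we have
$\varphi_1+s=\psi\ge|s|-C$, and so $s\ge-C$ there. Hence $\mu\le1$ on
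$\{s\le-C\}$. By \eqref{eq:gradient}, $\partial_s\log(1+\mu)\le1$, and
integration in $s$ completes the proof.
\end{proof}

Put $\chi=\chi_1$ and $u=\psi-\psi^0_1$, so that $\omega=\chi+\ddbar u$
on $X$. By Lemma~\ref{lem:C0}, $u\ge-C$ on $X$, and both $u$ and $\mu$
are bounded on each compact subset of $X$, uniformly for large $N$.

\begin{lemma}\label{lem:C2}
There are $A,C>0$ such that $\tr_\omega\chi\le Ce^{Au}$ on $X$ for all
$N\ge4$.
\end{lemma}

\begin{proof}
Let $h=-\log g_N$, evaluated at $\mu$. Then
\[
 h'=b_N+\frac{N-1}{N-\mu}>0,\qquad 0<h''\le\frac{h'}{N-\mu}.
\]
We use the first bound in \eqref{eq:gradient} when $\mu\le N/2$, and
the second when $\mu\ge N/2$. In both cases
\begin{equation}\label{eq:hH}
 h''H\le2(1+\mu)\,h' .
\end{equation}
Equation \eqref{eq:MAN} gives
\[
 \Ric(\omega)=\omega-h'\,\ddbar\mu-h''\sqrt{-1}\,\partial\mu\wedge\dbar\mu .
\]
Write $S=\tr_\omega\chi$ and $\mu_\chi=\partial_s\psi^0_1$. The latter
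is a fixed smooth function on $X_1$ with values in $[-1,1]$. The
Chern-Lu inequality and differentiation along $\xi$ give
\[
 \Delta_\omega\log S\ge\frac{\langle\Ric(\omega),\chi\rangle_\omega}{S}-C_0S,
 \qquad
 \xi S=-\langle\ddbar\mu,\chi\rangle_\omega+\tr_\omega\ddbar\mu_\chi ,
\]
where $\Delta_\omega=\tr_\omega\ddbar$ and $C_0$ depends only on
$\chi$. We may assume that $\ddbar\mu_\chi\le C_0\chi$.

Let $\mathcal L'=\Delta_\omega-h'\xi$. In $\mathcal L'\log S$, the two
terms containing $\ddbar\mu$ cancel. We also have
\[
 \langle\sqrt{-1}\,\partial\mu\wedge\dbar\mu,\chi\rangle_\omega=|\xi|^2_\chi\le SH .
\]
Together with \eqref{eq:hH}, this yields
\[
 \mathcal L'\log S\ge-C_0S-\bigl(C_0+2+2\mu\bigr)h' .
\]
On the other hand, $\mathcal L'u=n-S-h'(\mu-\mu_\chi)$. With
$A=C_0+6$, we obtain
\[
 \mathcal L'(\log S-Au)\ge S-An+h'\bigl(A(\mu-1)-C_0-2-2\mu\bigr).
\]
The last term is nonnegative when $\mu\ge2$, and it is uniformly
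bounded when $\mu\le2$. Hence $\mathcal L'(\log S-Au)\ge S-C$.

For fixed $N$, both $\omega$ and $\chi$ are K\"ahler forms on $X_1$, so
$S$ is bounded. Also $u=(N-1)s+O(1)$ as $s\to\infty$. Thus $\log S-Au$
attains its maximum at a point of $X$, where $S\le C$. Since $u\ge-C$,
the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}\textup{(i)}]
On a fixed compact subset of $X$, Lemma~\ref{lem:C2} bounds $\omega$
from below, while \eqref{eq:MAN} and Lemma~\ref{lem:C0} bound
$\omega^n$ from above. The metrics are therefore locally uniformly
equivalent to $\chi$, and $u$ is locally bounded in $C^{1,\gamma}$ for
every $\gamma<1$. Equation \eqref{eq:MAN} reads
\[
 \log\frac{(\chi+\ddbar u)^n}{\chi^n}
 =-\log g_N(\mu_\chi+\xi u)-u+\log\frac{A_Ne^{-\psi^0_1}\Omega}{\chi^n},
\]
and its right-hand side is locally bounded in $C^\gamma$. The interior
$C^{2,\gamma'}$ estimate of \cite{Wang} and Schauder theory now give
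local bounds for all derivatives of $u$.

Pass to a subsequence $N\to\infty$ along which $b_N$ and $A_N$ converge
and $u$ converges smoothly on compact sets. Then
$g_N(\lambda)\to e^{-c\lambda}$, where $c=1+\lim b_N\ge1$. The limit is
a smooth K\"ahler metric $\omega=\omega_\psi$ on $X$ with
\[
 e^{-c\mu}\omega^n=\mathrm{const}\cdot e^{-\psi}\Omega,\qquad
 \nabla^{1,0}\mu=\xi .
\]
Taking Ricci forms gives \eqref{eq:shrinker} with $f=c\mu$.

By \eqref{eq:mubounds}, the limit satisfies
$\{\mu<a\}\subset\{s\le C_a\}$ for every $a$, so $\mu$ is proper. By
\eqref{eq:gradient}, $|\partial\mu|^2\le1+\mu$. Thus $\sqrt{2+\mu}$ is
a proper function with bounded gradient, and $\omega$ is complete.
\end{proof}

\section{The fibres of a Type I flow}\label{sec:fibres}

In this section, we prove Theorem~\ref{thm:fibres}; the argument is
independent of Sections~\ref{sec:compact} and~\ref{sec:estimates}. The
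idea is that a Type I blow-up limit is smooth, so the general fibre of
its own Fano fibration is smooth. We show that this fibre is a limit of
fibres of $\Phi$ with multiplicity one.

Fix $y$ as in the theorem and a point $p\in X_y$. This point is
singular. Otherwise the metrics $\omega(t)$ would be uniformly
equivalent near $p$, and a smooth fibre passing close to $p$ would have
volume bounded below, contrary to \eqref{eq:flow}.

By Theorem~\ref{thm:EMT}, there are $t_j\to T$ such that the metrics
$\omega_j=(T-t_j)^{-1}\omega(t_j)$, based at $p$, converge to a
complete shrinker $(Z,\omega_Z,p_\infty)$. The parallel complex
structures subconverge, so $Z$ is a K\"ahler-Ricci shrinker. Thus there
are embeddings $\iota_j:U_j\to X$ of open sets exhausting $Z$ such that
\[
 \iota_j(p_\infty)=p,\qquad \iota_j^*\omega_j\to\omega_Z,\qquad
 \iota_j^*J\to J_Z,
\]
smoothly on compact sets. The curvature of $Z$ is bounded. By the
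noncollapsing of shrinkers \cite{LWheat}, its injectivity radius has a
positive lower bound.

\begin{lemma}\label{lem:basepoint}
The maps $\Phi\circ\iota_j$ converge to the constant $y$, uniformly on
compact subsets of $Z$.
\end{lemma}

\begin{proof}
Write $d_t$ for the distance at time $t$. On a compact subset of $Z$,
we have $d_{t_j}(p,\iota_j(\cdot))\to0$ uniformly. When $X$ is compact,
the Schwarz estimate shows that $\Phi$ is uniformly Lipschitz from
$(X,d_t)$ to a fixed metric on $Y$ \cite[Corollary~5.1]{JS2}, and the
lemma follows.

Suppose that $Y\subset\CC^r$ is affine. By \eqref{eq:typeI} and the
distance distortion estimate \cite[Lemma~8.3(b)]{Per},
$\partial_td_t\ge-C(T-t)^{-1/2}$. Hence $d_0\le d_t+C'$ for all $t$.
For large $j$, the image under $\iota_j$ of any given compact set
therefore lies in the closed $d_0$-ball of radius $C'+1$ about $p$. The
components of $\Phi$ are bounded on this fixed compact ball. By
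interior elliptic estimates, $\Phi\circ\iota_j$ subconverges to a
bounded holomorphic map $Z\to\CC^r$. By Theorem~\ref{thm:SZ}, every
such limit is constant, and its value at $p_\infty$ is $y$.
\end{proof}

Let $\pi:Z\to Y_Z$ be the fibration in Theorem~\ref{thm:SZ}. Since $Z$
is smooth, we can choose a fibre $F$ over a smooth point of $Y_Z$ along
which $\pi$ is a submersion. Its normal bundle is trivial, so $F$ is a
Fano manifold or a point. Fix $z\in F$. As $\Phi^{-1}(Y^\circ)$ is
dense in $X$, there are points $z_j\to z$ with
\[
 y_j=\Phi(\iota_j(z_j))\in Y^\circ .
\]
Lemma~\ref{lem:basepoint} gives $y_j\to y$.

\begin{lemma}\label{lem:cycle}
We have $\dim F=\ell$, and $X_{y_j}\subset\iota_j(U_j)$ for large $j$.
After passing to a subsequence, the submanifolds
$\Sigma_j=\iota_j^{-1}(X_{y_j})$ converge to $F$ in the Hausdorff
sense, and they converge as currents to $e[F]$ for some integer
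$e\ge1$.
\end{lemma}

\begin{proof}
By \eqref{eq:flow}, the $\omega_j$-volume of $X_{y_j}$ is independent
of $j$. These fibres are minimal submanifolds. By the monotonicity
formula and the bounded geometry of $Z$, there are $r_0,c_0>0$ with the
following property. For each $D$ and all large $j$, every point of
$X_{y_j}$ within distance $D$ of $\iota_j(z_j)$ is the center of an
$r_0$-ball in which $X_{y_j}$ has volume at least $c_0$.

The fibre is connected, so if it reached distance $D$, there would be
about $D/(2r_0)$ disjoint such balls. This is impossible for large $D$.
Hence the $\Sigma_j$ are defined and lie in a fixed compact subset of
$Z$.

A subsequence converges as integral currents. The limit is closed and
positive of bidimension $(\ell,\ell)$ for $J_Z$, so it is an effective
analytic cycle $\Sigma$ by King's theorem \cite{King}. By monotonicity,
the supports converge in the Hausdorff sense. The support of $\Sigma$
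is thus compact and connected, and it contains $z$. Since $Y_Z$ is
affine, it lies in a fibre of $\pi$, which must be $F$. In particular,
$\ell':=\dim F\ge\ell$.

Suppose that $\ell'>\ell$. The compact analytic set $X_y$ has a
neighborhood $W$ which deformation retracts onto it. As
$\dim X_y=\ell$, we have $H^{2\ell'}(W,\RR)=0$. By
Lemma~\ref{lem:basepoint} and the properness of $\Phi$,
$\iota_j(F)\subset W$ for large $j$. Then
\[
 0=\int_F\iota_j^*\omega_j^{\ell'}\longrightarrow\int_F\omega_Z^{\ell'}>0,
\]
a contradiction. So $\dim F=\ell$, and $\Sigma=e[F]$ because $F$ is
irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibres}]
Let $\operatorname{Td}_\ell$ denote the Todd form of degree
$(\ell,\ell)$ of a K\"ahler metric. Both $X_{y_j}\subset X$ and
$F\subset Z$ are Fano manifolds with trivial normal bundle. By the
Riemann-Roch theorem and Kodaira vanishing,
\[
 \int_{\Sigma_j}\iota_j^*\operatorname{Td}_\ell(\omega_j)
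   =\chi(\cO_{X_{y_j}})=1,\qquad
 \int_F\operatorname{Td}_\ell(\omega_Z)=\chi(\cO_F)=1 .
\]
By Lemma~\ref{lem:cycle}, the first integral converges to $e$ times the
second. Hence $e=1$.

The volumes of these submanifolds are integrals of powers of the
K\"ahler forms, so they converge as well. The minimal submanifolds
$\Sigma_j$ therefore converge to the smooth submanifold $F$ as
varifolds, with multiplicity one. By Allard's theorem \cite{All}, for
large $j$ they are normal graphs over $F$ which tend to zero in
$C^\infty$. Since $\iota_j^*J\to J_Z$, the complex structures of the
$X_{y_j}$, transported to $F$ by these graphs, converge smoothly to
that of $F$.
\end{proof}

\section{Unbounded curvature}\label{sec:unbounded}

In this section, we apply Theorem~\ref{thm:fibres} to families of
double planes. For a ternary quartic form $Q$, let $S_Q$ be the double
cover of $\PP^2$ branched along $Q=0$. We call $Q$ \emph{one-nodal} if
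this curve has a node as its only singularity.

\begin{lemma}\label{lem:separated}
Let $Q_j$ be smooth quartics converging to a one-nodal quartic $Q$.
Then the surfaces $S_{Q_j}$ do not converge smoothly, up to
diffeomorphism, to a Fano manifold.
\end{lemma}

\begin{proof}
Such a limit $F$ would be a del Pezzo surface with $K_F^2=2$. Its
anticanonical map would exhibit it as $S_{Q'}$ for a smooth quartic
$Q'$. For large $j$, the surfaces $S_{Q_j}$ are fibres of the Kuranishi
family of $F$ over points tending to the origin. Since $H^1(F,-K_F)=0$,
a basis of anticanonical sections extends over this family. Hence there
are quartics $Q_j'$, projectively equivalent to $Q_j$, with
$Q_j'\to Q'$.

Nodal quartics are stable for the action of $SL_3$
\cite[Chapter~4, \S2]{GIT}. So there is a homogeneous invariant $P$ of
some degree $d>0$ with $P(Q)\ne0$. The discriminant
$\operatorname{Disc}$ is an invariant of degree $27$. Thus
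$P^{27}/\operatorname{Disc}^d$ depends only on the projective
equivalence class of a smooth quartic. It tends to infinity along
$Q_j$, whereas it stays bounded along $Q_j'$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:general}
Let $k,d\ge1$. A general form $q(v,z)$ of bidegree $(d,4)$ defines a
smooth divisor in $\PP^k\times\PP^2$, and $q(v,\cdot)$ is one-nodal for
some $v$.
\end{lemma}

\begin{proof}
Smoothness follows from Bertini's theorem. The one-nodal quartics form
a dense open subset of the discriminant hypersurface in $\CC^{15}$,
along which this hypersurface is smooth. We can choose $q$ so that the
map $v\mapsto q(v,\cdot)$ meets this subset transversally at a given
point. Such an intersection persists under small perturbations of $q$.
The set of forms with a one-nodal fibre is therefore constructible with
nonempty interior, so it contains a dense Zariski open set.
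\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}\textup{(ii)}]
Let $\omega$ be the shrinker of Section~\ref{sec:estimates}, with
$f=c\mu$. Let $\Lambda_t$ be multiplication by $(1-t)^{-c/2}$ on the
fibres of $L^{-1}$. Then
\[
 \omega(t)=(1-t)\,\Lambda_t^*\omega,\qquad0\le t<1,
\]
is a complete solution of the K\"ahler-Ricci flow. Indeed,
\[
 \partial_t\omega(t)=-\Lambda_t^*\bigl(\omega-c\,\ddbar\mu\bigr)=-\Ric(\omega(t)).
\]

The map $\Phi:X\to\CC^{k+1}$ is proper and surjective. Its fibre over
$0$ is $M$, and its fibre over $v\ne0$ is $S_{q(v,\cdot)}$, so all
fibres are connected. Restricting \eqref{eq:shrinker} to a smooth fibre
shows that \eqref{eq:flow} holds with $T=1$ and $\ell=2$.

Suppose that $\omega$ has bounded curvature. Then $\omega(t)$ satisfies
\eqref{eq:typeI}. Choose $v\ne0$ such that $q(v,\cdot)$ is one-nodal.
By Theorem~\ref{thm:fibres}, there are points $v_j\to v$ such that the
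smooth surfaces $S_{q(v_j,\cdot)}$ converge smoothly to a Fano
manifold. This contradicts Lemma~\ref{lem:separated}. The assertion
about general $q$ is Lemma~\ref{lem:general}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:examples} with $k=n-3$ and a general form $q$.
The products of the example of complex dimension seven with the
Gaussian shrinkers $\RR^j$ give all real dimensions at least $14$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threefold}]
The bundle $-K_X$ is the pullback of $\cO(1,1)$, so it is ample. The
class of the flow is $2\pi(T-t)c_1(X)+\Phi^*[\theta_Y]$, which is
K\"ahler exactly when $t<T$. By \cite{TZ}, the maximal existence time
is $T$, and \eqref{eq:flow} holds. By Lemma~\ref{lem:general}, one
fibre of $\Phi$ is branched along a one-nodal quartic. The Type I bound
would contradict Theorem~\ref{thm:fibres} and
Lemma~\ref{lem:separated}.
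\end{proof}

\end{document}
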